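\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ins}{\textsf{insert}}
\newcommand{\meld}{\textsf{meld}}
\newcommand{\dk}{\textsf{decrease-key}}
\newcommand{\dm}{\textsf{delete-min}}

\title{A Tight Analysis of the Forward Variant of Pairing Heaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pairing heap is a self-adjusting priority queue, and its forward variant restructures the heap in one left-to-right pass after each deletion.
Whether this variant runs in logarithmic amortized time was left open by Fredman, Sedgewick, Sleator, and Tarjan in 1986.
The best previous bound for insertion and deletion is $O(\log n\cdot 4^{\sqrt{\log n}})$, where $n$ is the number of stored items.
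We prove that the forward variant takes amortized $O(\log n)$ time per deletion, $O(\log\log n)$ time per key decrease, and constant time per insertion and meld, matching the known lower bounds.
The same proof gives these bounds for the pure pairing heap of Tarjan and Xu.
\end{abstract}

\section{Introduction}

A heap stores a set of items with keys under the operations \ins, \meld, \dk, and \dm.
The Fibonacci heap~\cite{FT} performs \dm{} in amortized $O(\log n)$ time and the other operations in amortized constant time, at the price of keeping balance information in every node.

The \emph{pairing heap} of Fredman, Sedgewick, Sleator, and Tarjan~\cite{FSST} keeps no such information.
It is a single heap-ordered tree.
When the root is deleted, its children are linked in pairs from left to right, and the winners are then accumulated into one tree.
The standard variant accumulates from right to left.
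This makes a deletion resemble a splay~\cite{ST85}, and an amortized $O(\log n)$ bound follows from that resemblance.

The same paper proposes the \emph{forward} (or front-to-back) \emph{variant}, which accumulates from left to right and therefore needs only one pass.
The resemblance to splaying is then lost.
Fredman et al.\ obtained only an $O(\sqrt n)$ bound and left the analysis open.
Three decades later, Dorfman, Kaplan, Kozma, and Zwick~\cite{DKKZ} proved an amortized bound of $O(\log n\cdot 4^{\sqrt{\log n}})$ for \ins{} and \dm.
To our knowledge, no polylogarithmic bound was known, even for $n$ insertions followed by $n$ deletions.

Our main contribution is to settle this problem.
We show that the forward variant takes amortized $O(\log n)$ time per \dm, $O(\log\log n)$ time per \dk, and $O(1)$ time per \ins{} and \meld.
The first bound is optimal by the lower bound for sorting.
The second matches the lower bound of Fredman~\cite{Fredman}, by which pairing heaps and their variants need amortized $\Omega(\log\log n)$ time per \dk{} if the other operations take $O(\log n)$.

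Our proof has some resemblance to the analysis of sequential access in splay trees by Kakimura and Terai~\cite{KT}, which refines that of Elmasry~\cite{Elmasry04}.
They color vertices according to their history, build a potential from the numbers of colored vertices on spines, and make this potential pay for the exceptional pairs at the two ends of the spine being paired.
Our argument works on lists of siblings, with integers as colors, and we apply it repeatedly to its own output.
In Section~\ref{sec:pure}, we use the same argument to improve the bound for \dk{} in pure pairing heaps from $O(\log\log n\cdot\log\log\log n)$~\cite{TX} to $O(\log\log n)$.

\subsection{Other Related Work}

For the standard variant, Iacono~\cite{Iacono} showed that \ins{} and \meld{} take amortized constant time, and Sinnamon and Tarjan~\cite{STins} simplified his proof.
Pettie~\cite{Pettie} gave the first sublogarithmic bound for \dk, namely $O(2^{2\sqrt{\log\log n}})$.
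Iacono and \"Ozkan~\cite{IO} proved an $\Omega(\log\log n)$ lower bound in a model different from Fredman's.

Sinnamon and Tarjan~\cite{ST25} obtained tight bounds for slim and smooth heaps.
For multipass pairing heaps, their bounds are tight up to a factor of $\log\log\log n$ for \dk.
Tarjan and Xu~\cite{TX} extended the latter analysis to pure pairing heaps.
Chmel et al.~\cite{Chmel} used related ideas to prove that splay trees are $O(\log\log n\cdot(\log\log\log n)^2)$-competitive.

\section{Pairing Heaps}

A pairing heap is a rooted tree whose nodes are the items, and in which no node has a smaller key than its parent.
The children of each node are ordered from left to right.
A \emph{link} of two roots makes the one with the larger key the leftmost child of the other, with equal keys ordered arbitrarily.
We write $(w,x)$ for a link with \emph{winner} $w$ and \emph{loser} $x$.
The minimum is found at the root, and the heap is updated as follows.
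\begin{enumerate}
\item \meld. Link the roots of the two heaps, if both are nonempty.
\item \ins{} $x$. Meld the heap with the one-node heap $x$.
\item \dk{} $x$. Lower the key of $x$. If $x$ is not the root, cut $x$ with its subtree from its parent, and link $x$ with the root.
\item \dm. Remove the root and combine its children as in Definition~\ref{def:forward}.
\end{enumerate}
An arbitrary item is deleted by decreasing its key to $-\infty$ and invoking \dm.

\begin{definition}\label{def:forward}
Let $x_1,\dots,x_k$ be the children of the removed root, from left to right.
The \emph{forward variant} combines them in two rounds.
\begin{itemize}
\item \textbf{Pairing round:} Link $x_1$ with $x_2$, $x_3$ with $x_4$, and so on, leaving $x_k$ alone if $k$ is odd. Let $y_1,y_2,\dots$ be the remaining roots, from left to right.
\item \textbf{Accumulation round:} The first \emph{accumulator} is $y_1$. For $i=2,3,\dots$, link the accumulator with $y_i$, and let the winner be the accumulator.
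\end{itemize}
\end{definition}

Interleaving the two rounds in one pass produces the same tree.
A \dm{} takes $O(k+1)$ time, and every other operation takes constant time.
Logarithms are to base $2$, and we write $t^+=\max\{t,0\}$ and $h(n)=\log\log(n+4)$.

\section{Main Theorem}\label{sec:main}

Fix a sequence of $m$ operations that starts with empty heaps.
For each operation, $n$ denotes the number of items in the heap or heaps involved, including an item being inserted or deleted.
Let
\[
B=m+\sum_{\text{\dm}}\log n+\sum_{\text{\dk}}h(n),
\]
where each sum ranges over the operations of the indicated type.

\begin{theorem}\label{thm:main}
The forward variant executes the sequence in $O(B)$ time.
\end{theorem}

Section~\ref{sec:pre} reduces the theorem to counting certain links in an auxiliary forest.
Section~\ref{sec:mainproof} counts them using three lemmas, which are proved in Sections~\ref{sec:defects}--\ref{sec:pairs}.
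We do not optimize constants.

\subsection{Preliminaries}\label{sec:pre}

\paragraph*{The forest of real links}
The following terms are adapted from~\cite{STins}.
An item is \emph{temporary} if it is deleted at some point of the sequence, and \emph{permanent} otherwise.
A link is a \emph{d-link} if it lasts until its winner is deleted, and \emph{phantom} otherwise.
In particular, every link won by a permanent item is phantom.
A phantom link is either cut by a \dk{} or present at the end, so there are at most $m$ phantom links.
A d-link with a temporary loser is \emph{real}.

Let $F$ be the ordered forest formed by the temporary items and real links that currently exist.
We keep a root $r$ that is being deleted in $F$, as the parent of the roots being combined, until the deletion ends.
Then $F$ evolves by the following \emph{moves}.
\begin{enumerate}
\item A \emph{creation} adds an isolated node.
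\item A \emph{join} $(w,x)$ makes a root $x$ the leftmost child of another root $w$.
\item A \emph{pairing round} at a root $r$ links some disjoint pairs of adjacent children of $r$. We call these links \emph{pairs}. Afterwards, some children of $r$ are \emph{released}, that is, they become roots.
\item An \emph{accumulation round} at $r$ follows each pairing round at $r$. The children of $r$ are divided into \emph{segments} of consecutive nodes, and the leftmost node of a segment is its \emph{head}. The heads are processed from left to right. A head may first win a link against the preceding head (a \emph{head link}). It then wins links against the other nodes of its segment, from left to right (\emph{adoptions}). Finally, $r$ disappears.
\end{enumerate}
Indeed, the joins are the real links made outside deletions.
In a deletion, the heads are the temporary items that serve as accumulators, and we release every other temporary child of $r$ that loses a phantom link during the deletion.
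The cut in a \dk{} removes a phantom link and does not change $F$.

A \emph{chain} is a maximal sequence of heads of one round in which each head loses to the next.
The last head of a chain either loses a phantom link or becomes the root of the heap.

\paragraph*{Quantities to be bounded}
Let $N$ be the number of pairs and $H$ the number of heads, summed over all rounds.
Let $\ell$ be the sum, over all deletions, of the number of children of the deleted root in the actual heap.
The running time is $O(m+\ell)$.

\begin{lemma}\label{lem:degree}
It holds that $\ell\le 6N+4H+17m$.
\end{lemma}
\begin{proof}
Call a real link \emph{special} if the preceding d-link won by the same node has a permanent loser, and let $S$ be the number of special links.
At most $m+N$ of them are joins or pairs.
A special link in an accumulation round is either the first d-link won by its head in that round, or it directly follows a d-link lost by a permanent item in that round.
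A permanent item reaches an accumulation round only by winning a phantom link in the pairing round or by being left alone, which happens at most $2m$ times in total.
Hence $S\le N+H+3m$.

When $r$ is deleted, its children are the losers of all the d-links won by $r$, the latest being leftmost.
If $r$ has won $s$ special links, then this list changes between temporary and permanent items at most $2s+1$ times.
Every link of the pairing round is real, is phantom, or is made at one of these changes.
Thus the pairing rounds make at most $N+m+(2S+m)$ links, and $\ell\le 2(N+2S+2m)+m$.
\end{proof}

The next lemma uses a time-shifting argument of the kind found in~\cite{STins,TX}.

\begin{lemma}\label{lem:shift}
The sum of $h(n)$ over all joins and chains is $O(B)$, where $n$ refers to the operation in which the join or chain occurs.
\end{lemma}
\begin{proof}
The joins made by \dk{} and the chains that end in the new root contribute $O(B)$.
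For the others, we place tokens on temporary items.
An item receives a token when it loses a link in an \ins{} or \meld, and returns it when it next becomes the root of its heap.
It also receives a token when it loses a phantom link, and returns it when that link is cut.
It suffices to bound the sum of $h(n)$ over all placements of tokens.

An item holds at most two tokens at a time, and none when it is deleted.
Tokens are returned only in a \dk{} or \dm, at most two per operation.
Give each token the value $h(n')$, where $n'$ is the current size of its heap.
The total value is zero at the beginning and at the end, so the sum in question is at most the total decrease of the value.
Returned tokens account for a decrease of $O(B)$.
The only other decrease occurs when a heap shrinks at the end of a deletion, and it is at most $2n(h(n)-h(n-1))=O(1)$.
\end{proof}

\subsection{Main Proof}\label{sec:mainproof}

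From now on we work in $F$.
We give each node an integer label, thinking of nodes with small labels as likely winners.
The color of a node records the label of a node to which it has lost.

\begin{definition}\label{def:labeling}
A \emph{labeling} $f$ is obtained by inserting \emph{relabelings} between the moves.
It gives each node $x$ a \emph{label} $f(x)\in\mathbb Z$, and each non-root a \emph{color} $c(x)\le f(x)$, as follows.
\begin{enumerate}
\item A node is created with label $0$.
\item A relabeling changes the label of one node $x$ to another integer $t$. If $x$ is not a root, its color becomes $\min\{c(x),t\}$.
\item For each link $(w,x)$ of a move, the label of $x$ becomes $\max\{f(x),f(w)\}$. The color of $x$ becomes $\max\{c(x),f(w)\}$ if the link is an adoption, and $f(w)$ otherwise.
\end{enumerate}
We require that
\begin{equation}\label{eq:root}
c(x)\ge f(r)\quad\text{for every child $x$ of $r$ at the start of each round at $r$.}
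\end{equation}
The \emph{cost} $U(f)$ is the sum of the absolute values of all label changes under rules 2 and 3.
\end{definition}

In rule 3, and whenever we discuss a move, labels and colors are taken just before the move.
A prime indicates a value just after the move.

The rules involve only minima and maxima.
Hence, if $\eta$ is a nondecreasing integer-valued function with $\eta(0)=0$, then $\eta\circ f$ is a labeling with colors $\eta\circ c$.

\begin{definition}\label{def:defect}
The \emph{slack} of a non-root $x$ is $\gamma(x)=f(x)-c(x)$, and the slack of a root is $0$.
\begin{itemize}
\item A pair or head link $(w,x)$ is a \emph{descent} if $c(x)>c(w)$. Its \emph{depth} is $c(x)-c(w)$.
\item For a head $y$, let $c^*(y)$ be the minimum of $f(y)$ and the largest color in the segment of $y$. There is an \emph{ascent} at $y$ if $c^*(y)>c(y)$. Its \emph{depth} is $c^*(y)-c(y)$.
\item A \emph{tie} is a pair or head link $(w,x)$ with $f(w)\ge f(x)$, or an adoption $(w,x)$ with $f(w)\ge f(x)>0$.
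\end{itemize}
Descents and ascents are called \emph{defects}.
We denote by $E(f)$ the sum of the cube roots of the depths of all defects, by $D(f)$ the sum of the depths of all descents, and by $T(f)$ the number of ties.
\end{definition}

Note that there are at most $E(f)$ defects.
In a round, we put $\gamma^*(y)=f(y)-c^*(y)$ if $y$ is a head of that round, and $\gamma^*(y)=\gamma(y)$ otherwise.
Thus $0\le\gamma^*(y)\le\gamma(y)$.
Up to error terms, a link subtracts the slack of the winner from that of the loser.

\begin{lemma}\label{lem:subtract}
Let $(w,x)$ be a link of a round.
Let $e=f'(x)-f(x)$, and let $\Delta$ be the depth of the link if it is a descent and $0$ otherwise.
Then
\[
\gamma^*(w)+\gamma'(x)\le\gamma(x)+e+\Delta .
\]
\end{lemma}
\begin{proof}
For a pair or head link, we have $\gamma(w)+\gamma'(x)=f'(x)-c(w)\le\gamma(x)+e+\Delta$.
For an adoption, we have $c^*(w)\ge\min\{f(w),c(x)\}$, and so $\gamma^*(w)\le(f(w)-c(x))^+=c'(x)-c(x)$.
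Adding $\gamma'(x)=f'(x)-c'(x)$ gives the claim.
\end{proof}

By Lemma~\ref{lem:subtract}, the winner of a link tends to have the smaller slack.
We can therefore use the slacks, on a compressed scale, as new labels.

A \emph{gauge} is a nondecreasing subadditive function $\zeta:\mathbb Z_{\ge0}\to\mathbb Z_{\ge0}$ such that $\zeta(t)\le60t^{1/3}$ for all $t$, and
\begin{equation}\label{eq:separate}
\zeta(p)<\zeta(q)\quad\text{whenever $q\ge1$ and $2p\le q$.}
\end{equation}
We use the three gauges
\[
\lambda(t)=\lceil\log(t+1)\rceil,\qquad \psi(t)=\lceil20t^{1/3}\rceil,\qquad\text{and}\qquad\psi\circ\psi .
\]
Only~\eqref{eq:separate} needs comment.
It is clear for $p=0$, and it holds for $\lambda$ because $\lambda(t)$ is the number of binary digits of $t$.
For $p\ge1$, we have $\psi(2p)/\psi(p)\ge2^{1/3}/1.05>1.06^3$.
This proves it for $\psi$, and gives $20\psi(2p)^{1/3}>20\psi(p)^{1/3}+1$, which proves it for $\psi\circ\psi$.

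\begin{definition}\label{def:derived}
Let $f$ be a labeling with slack $\gamma$, and let $\zeta$ be a gauge.
The \emph{derived labeling} $f^\zeta$ uses the following relabelings, omitting those that change nothing.
\begin{itemize}
\item After each move and each relabeling of $f$, every node $x$ is relabeled to $\zeta(\gamma(x))$.
\item Immediately before each accumulation round, every head $y$ is relabeled to $\zeta(\gamma^*(y))$.
\end{itemize}
\end{definition}

The labels and colors of $f^\zeta$ are nonnegative, and every root has label $0$ at the start of every move.
In particular, $f^\zeta$ satisfies~\eqref{eq:root}.

The proof of Theorem~\ref{thm:main} rests on the next three lemmas.

\begin{lemma}\label{lem:defects}
For any labeling $f$ and any integer $K\ge1$, it holds that
\[
E(f)\le48K\,U(f)+24\ell/K .
\]
\end{lemma}

\begin{lemma}\label{lem:derived}
Let $f$ be a labeling, let $\zeta$ be a gauge, and let $J$ be the sum of $\zeta((f(x)-f(w))^+)$ over all joins $(w,x)$.
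Then
\begin{align*}
U(f^\zeta)&\le120\,(U(f)+E(f))+2J,\\
T(f^\zeta)&\le T(f)+U(f)+E(f)+U(f^\zeta).
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:pairs}
For any derived labeling $g$, there is a labeling $b$ such that
\[
U(b)\le2\,(U(g)+T(g)+H+2m)\quad\text{and}\quad N\le U(g)+D(g)+U(b)+E(b).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a quantity $X$ that is defined for every operation sequence.
We call $X$ \emph{small} if, for every $\varepsilon>0$, there is a constant $C_\varepsilon$, independent of the sequence, such that $X\le C_\varepsilon B+\varepsilon\ell$.
Sums and constant multiples of small quantities are small.
Moreover,
\begin{equation}\label{eq:small}
\text{if $U(f)$ is small, then $E(f)$ is small.}
\end{equation}
To see this, apply Lemma~\ref{lem:defects} with $K=\lceil48/\varepsilon\rceil$, and use the smallness of $U(f)$ with $\varepsilon/(96K)$ in place of $\varepsilon$.
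We will show that $H$ and $N$ are small.

\medskip\noindent\emph{Step 1: labels from sizes.}
The \emph{size} of a node is the number of its descendants in $F$, including itself.
It does not decrease until the deletion of the node begins.
Define a labeling $f_0$ as follows: just before each move, every node that wins a link in the move is relabeled to $-\lfloor\log s\rfloor$, where $s$ is its size after the move.
Every link $(w,x)$ then has $f_0(w)\le f_0(x)$, so labels only decrease.
The label of a node starts at $0$ and is at least $-\log n$ when the node is deleted.
Hence $U(f_0)\le B$.

The color of a non-root is always at least the label of its parent.
Indeed, this holds when the link is made, and the label of the parent only decreases.
A non-root is relabeled only while it is a child of a root $r$ being deleted, and its new label is at least $f_0(r)$.
Thus~\eqref{eq:root} holds.
It also follows that the children of $r$ have slack at most $-f_0(r)\le\log n$.

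Since no label is positive, a tie $(w,x)$ is a pair or head link after which both sizes lie in the same interval $[2^i,2^{i+1})$.
The size of $w$ before the round was then less than $2^i$, so $w$ was relabeled just before the round.
A node wins at most one pair or head link per round, and hence $T(f_0)\le U(f_0)\le B$.

\medskip\noindent\emph{Step 2: the number of heads.}
Let $f_1=f_0^\lambda$.
A join $(w,x)$ has $f_0(x)-f_0(w)\le\log n$, and $\lambda(\lfloor\log n\rfloor)=O(h(n))$.
By Lemma~\ref{lem:shift}, Lemma~\ref{lem:derived} applies with $J=O(B)$.
Together with~\eqref{eq:small}, it shows that $U(f_1)$ and $T(f_1)$ are small.

Consider a chain $y_1,\dots,y_k$.
Just before its round, the labels $f_1(y_i)$ lie between $0$ and $\lambda(\lfloor\log n\rfloor)$.
If the head link $(y_{i+1},y_i)$ is not a tie of $f_1$, then $f_1(y_{i+1})\le f_1(y_i)-1$.
The number of such links in the chain is therefore at most
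\[
\lambda(\lfloor\log n\rfloor)+\sum_{i<k}\bigl(f_1(y_{i+1})-f_1(y_i)\bigr)^+ .
\]
The $i$th term of the sum is the amount by which rule 3 raises the label of $y_i$.
Summing over all chains and using Lemma~\ref{lem:shift}, we obtain $H\le O(B)+U(f_1)+T(f_1)$.
Thus $H$ is small.

\medskip\noindent\emph{Step 3: the number of pairs.}
Let $f_2=f_1^{\psi}$ and $f_3=f_1^{\psi\circ\psi}$.
Both ends of a join have label $0$ in $f_1$, so Lemma~\ref{lem:derived} applies to these two labelings with $J=0$.
With~\eqref{eq:small}, it shows that $U(f_2)$, $E(f_2)$, $U(f_3)$, and $T(f_3)$ are small.

By Definition~\ref{def:derived}, we have $f_3=\psi\circ f_2$.
Hence every descent of $f_3$ is a descent of $f_2$.
If its depth in $f_2$ is $\Delta$, then its depth in $f_3$ is at most $\psi(\Delta)\le21\Delta^{1/3}$ by subadditivity.
Therefore $D(f_3)\le21E(f_2)$ is small.
Now apply Lemma~\ref{lem:pairs} to $g=f_3$.
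The cost $U(b)$ is small, so $E(b)$ is small by~\eqref{eq:small}, and so is $N$.

\medskip
By Lemma~\ref{lem:degree}, $\ell$ itself is small.
Taking $\varepsilon=1/2$ yields $\ell=O(B)$, and the running time is $O(m+\ell)=O(B)$.
\end{proof}

\paragraph*{Comparison with earlier analyses}
In sequential access~\cite{Elmasry04,KT}, the spine being paired has one color except at its top, so only the top and bottom pairs are exceptional.
A list of siblings in a heap may contain many colors, and every run of colors has its own two ends.
As in~\cite{KT}, our potential has a term that varies only while a count of colored nodes is below a cutoff.
We do not need the quadratic term of~\cite{Elmasry04,KT}.

Several ingredients come from work on heaps and splay trees.
Sizes that count only real links, and hence never decrease, are due to Sinnamon and Tarjan~\cite{STins,ST25}.
The label $f_1$ is a version of their doubly logarithmic potential, which follows Pettie's use of a slowly growing function of a size ratio~\cite{Pettie}.
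The analysis of Dorfman et al.~\cite{DKKZ} also tracks differences between parents and children, measured by key ranks.
The open and closed runs of Section~\ref{sec:defects} are related to the growing and shrinking groups of Tarjan and Xu~\cite{TX} and to the lazy intervals of Chmel et al.~\cite{Chmel}.

Two points are specific to our proof.
First, the potential on nested runs does not increase when an accumulation round cuts a list into segments and reverses them.
Second, Lemma~\ref{lem:defects} holds for every labeling, so it can be applied again to the slacks.
This turns a bound on the cube roots of the depths into a bound on the depths themselves, at the loss of only a constant factor.

\subsection{Proof of Lemma~\ref{lem:defects}}\label{sec:defects}

Fix a labeling $f$ and an integer $K\ge1$.
For a node $v$ with children $x_1,\dots,x_k$ from left to right, the \emph{word} of $v$ is
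\[
W(v)=\bigl(f(v),c(x_1),\dots,c(x_k)\bigr).
\]
We identify a child with its position in this word.

\begin{definition}\label{def:potential}
For $j\in\mathbb Z$, a \emph{$j$-run} of a word is a maximal nonempty interval of positions whose letters are at least $j$.
Runs with different $j$ are regarded as distinct.
The \emph{own letters} of a $j$-run are its letters equal to $j$.
A run is \emph{open} if it contains the first position, and \emph{closed} otherwise.
An open run has \emph{weight} $0$, and a closed run with $s$ own letters has weight $1+\min\{s,K\}$.
The \emph{potential} $\Phi$ is the total weight of the runs in the words of all nodes.
\end{definition}

A word has finitely many closed runs, and merging two $j$-runs does not increase their total weight.
We call a closed run \emph{long} if it has more than $K$ own letters.
Every position is an own letter of exactly one run, so the word of a node with $k$ children has at most $k/K$ long runs.

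\begin{lemma}\label{lem:count}
The number of defects of $f$ is at most $6K\,U(f)+3\ell/K$.
\end{lemma}
\begin{proof}
We follow the changes of $\Phi$.
In each move, we first change the forest and the colors, and then raise the labels as required by rule 3.

\medskip\noindent\emph{Label changes.}
Suppose that one letter changes between $j-1$ and $j$.
This affects only the $j$-runs at or next to it, and the number of own letters of its $(j-1)$-run.
Raising the letter creates, extends, or merges $j$-runs, and increases $\Phi$ by at most $2$.
Lowering it produces at most one additional closed $j$-run and adds an own letter to a $(j-1)$-run, so $\Phi$ increases by at most $K+2\le3K$.
A unit change of a label changes at most two letters, each by one.
Hence label changes increase $\Phi$ by at most $6K\,U(f)$ in total.

\medskip\noindent\emph{Creations and joins.}
The word of a new node has no closed run.
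A join $(w,x)$ repeats the first letter of $W(w)$.
Neither move changes $\Phi$.

\medskip\noindent\emph{A pairing round at a root $r$ with $k$ children.}
The word of each winner has its first letter repeated, which does not change $\Phi$.
The losers and the released nodes are erased from $W(r)$.
Each $j$-run of the new word is a union of remainders of old $j$-runs, and it is closed only if all of them were closed.
Thus $\Phi$ does not increase.
Moreover, it drops by at least one for each erased own letter of a closed run that was not long.

Let $(w,x)$ be a descent, and let $R$ be the $c(x)$-run containing $x$.
By~\eqref{eq:root}, we have $f(r)\le c(w)<c(x)$.
Hence $R$ is closed, and $x$ is an own letter at one of its two ends.
The long runs account for at most $2k/K$ descents.
The number of descents is therefore at most $2k/K$ plus the drop of $\Phi$.

\medskip\noindent\emph{An accumulation round at a root $r$ with $k$ children.}
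The word $W(r)$ disappears.
Consider a segment $y,x_1,\dots,x_p$, and put $t=f(y)$.
The letters
\[
\max\{c(x_p),t\},\ \dots,\ \max\{c(x_1),t\},
\]
followed by $t$ if $y$ wins a head link, are inserted after the first letter of $W(y)$.
For $j\le t$, all of them enter the open $j$-run, and the closed $j$-runs do not change.
For $j>t$, each $j$-run $R$ of $W(r)$ that meets the segment leaves a \emph{piece} in $W(y)$, namely the reversal of its intersection with the segment.
We weigh a piece as a closed $j$-run.
It may merge with an old $j$-run of $W(y)$, which can only lower the total weight.

If $R$ leaves a piece in $W(y)$, then $c(y)\le t<j$, so $R$ does not contain $y$.
Hence $R$ is closed and begins in the segment of $y$.
It follows that each closed run of $W(r)$ leaves at most one piece, and that open runs leave none.
Define the \emph{surplus} of a closed run of $W(r)$ as its weight minus the weight of its piece, if any.
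Every surplus is nonnegative, and $\Phi$ drops by at least their sum.
We now assign each defect to a closed run of $W(r)$.
\begin{description}
\item[(a) An ascent at $y$.]
Let $j=c(y)+1$.
Some node of the segment has color at least $j$.
Its $j$-run $R$ does not contain $y$, so $R$ is closed and begins in this segment.
Since $j\le f(y)$, the run $R$ leaves no piece, and its surplus is its whole weight.
\item[(b) A descent $(w,y)$.]
Let $R$ be the $c(y)$-run containing $y$.
Since $f(r)\le c(w)<c(y)$, the run $R$ is closed and ends in the segment of $y$.
The head $y$ is an own letter of $R$ and belongs to no piece.
Hence $R$ is long or has surplus at least $1$.
\end{description}
A run begins in one segment and ends in one segment, so it receives at most one defect of each kind.
If it receives both, then its surplus is its whole weight, which is at least $2$.
The number of defects is therefore at most $k/K$ plus the drop of $\Phi$.

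\medskip
The values of $k$ sum to at most $\ell$ for each type of round.
Since $\Phi$ is initially zero and never negative, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:defects}]
Let $i\ge0$ and $d=4^i$.
For $s\in\{0,\dots,d-1\}$, put $\eta_s(t)=\lfloor(t+s)/d\rfloor$.
For any integers $t$ and $u$, the average of $|\eta_s(t)-\eta_s(u)|$ over $s$ is $|t-u|/d$.
Hence $U(\eta_s\circ f)\le U(f)/d$ for some $s$.
Every defect of $f$ of depth at least $d$ is also a defect of $\eta_s\circ f$.
We apply Lemma~\ref{lem:count} to $\eta_s\circ f$ with $2^iK$ in place of $K$.
It shows that $f$ has at most $2^{-i}(6K\,U(f)+3\ell/K)$ defects of depth at least $4^i$.
Consequently,
\[
E(f)\le\sum_{i\ge0}4^{(i+1)/3}\,2^{-i}\bigl(6K\,U(f)+3\ell/K\bigr)\le8\bigl(6K\,U(f)+3\ell/K\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:derived}}\label{sec:derived}

In this subsection, slacks and defects refer to $f$.

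\paragraph*{The cost}
The labels of $f^\zeta$ start at $0$ and stay nonnegative, so $U(f^\zeta)$ is at most twice their total increase.
A relabeling that lowers $f(x)$ does not increase $\gamma(x)$.
One that raises $f(x)$ by $e$ increases $\zeta(\gamma(x))$ by at most $\zeta(e)\le60e$.
In a join $(w,x)$, both derived labels are $0$, and that of $x$ then rises to $\zeta((f(x)-f(w))^+)$.
The joins thus contribute $J$.

Consider a round, together with the relabelings that Definition~\ref{def:derived} places immediately before and after it.
A node that loses no link either keeps its slack and its derived label, or becomes a root.
In both cases its derived label does not increase.

Suppose that $x$ loses a link $(w,x)$, and let $e$ and $\Delta$ be as in Lemma~\ref{lem:subtract}.
Put $A=\gamma(x)-\gamma^*(x)$, which is the depth of the ascent at $x$ if there is one, and $0$ otherwise.
The derived label of $x$ takes the successive values
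\[
\zeta(\gamma(x)),\qquad\zeta(\gamma^*(x)),\qquad\max\{\zeta(\gamma^*(x)),\zeta(\gamma^*(w))\},\qquad\zeta(\gamma'(x)).
\]
The second value is at most the first and at most the third.
By Lemma~\ref{lem:subtract}, the last two values are at most $\zeta(\gamma^*(x)+A+e+\Delta)$.
By subadditivity, the total increase is at most
\[
\zeta(A)+\zeta(e)+\zeta(\Delta)\le60\,(A^{1/3}+e+\Delta^{1/3}).
\]
Each defect and each label change of $f$ is used at most once.
The derived labels therefore increase by at most $60(U(f)+E(f))+J$ in total, which gives the first inequality.

\paragraph*{The ties}
Among the ties $(w,x)$ of $f^\zeta$, at most $U(f)$ have $e>0$, and at most $E(f)$ have $\Delta>0$ or $A>0$.
Consider a tie with $e=\Delta=A=0$, and put $p=\gamma^*(w)$ and $q=\gamma(x)$.
Then $\zeta(p)\ge\zeta(q)$, and Lemma~\ref{lem:subtract} gives $\gamma'(x)\le q-p$.
\begin{description}
\item[1. When $q\ge1$.]
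By~\eqref{eq:separate}, we have $2p>q$, and hence $2\gamma'(x)<q$.
Using~\eqref{eq:separate} again, we obtain $\zeta(\gamma'(x))<\zeta(q)$.
Thus the derived label of $x$ drops right after the round.
There are at most $U(f^\zeta)$ such ties.
\item[2. When $q=0$.]
The derived label of $x$ is $0$, so the tie is not an adoption.
Since $\gamma'(x)=0$ and $e=0$, we have $f(x)=c'(x)=f(w)$.
Thus the link is a tie of $f$, and there are at most $T(f)$ such ties.
\end{description}
Adding the four counts gives the second inequality.\qed

\subsection{Proof of Lemma~\ref{lem:pairs}}\label{sec:pairs}

In this subsection, slacks and ties refer to $g$.
We divide the pairs according to the slack of the winner.

\paragraph*{Winners with positive slack}
The sum of all slacks starts at zero and is never negative.
A join does not change it, since both of its ends have label $0$.
A relabeling increases it by at most the change of the label, and turning a node into a root does not increase it.
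By Lemma~\ref{lem:subtract}, a link $(w,x)$ of a round increases it by at most $e+\Delta-\gamma^*(w)$.
Hence the sum of $\gamma^*(w)$ over all links of all rounds is at most $U(g)+D(g)$.
In particular, at most $U(g)+D(g)$ pairs have a winner with positive slack.

\paragraph*{Winners with zero slack}
We define a labeling $b$ with labels $0$ and $1$ by the following relabelings.
\begin{enumerate}
\item A node is raised to $1$ after its creation, and lowered to $0$ just before its deletion begins.
\item Each head is lowered to $0$ immediately before its accumulation round, and raised to $1$ immediately after it.
\item Whenever a non-root is relabeled in $g$, and whenever a node has lost a join or a tie, its label is lowered to $0$ and raised to $1$ again.
\end{enumerate}
Condition~\eqref{eq:root} holds by item 1.
The moves themselves change no label of $b$, since both ends of a join or pair have label $1$, and every other link has a winner with label $0$.
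There are at most $m$ nodes and at most $m$ joins, so $U(b)\le2(U(g)+T(g)+H+2m)$.

Call a non-root \emph{marked} if its color in $b$ is $0$.
A pair or join leaves its loser unmarked, until item 3 is applied.
An adoption does not change the color of its loser.
Neither does a head link, whose loser is already marked by item 2.
Thus a node becomes marked only when its label in $b$ is lowered.

We claim that every non-root with zero slack is marked, once the relabelings above have been made.
We use induction over the moves and the relabelings of $g$.
By item 3, it suffices to consider the loser $x$ of a link $(w,x)$ of a round that is not a tie.
If the link is a pair or head link, then $\gamma'(x)=g(x)-g(w)>0$.
If it is an adoption, then either $g(x)=0$, in which case $\gamma(x)=0$, or $g(w)<g(x)$, in which case $\gamma'(x)=\min\{\gamma(x),g(x)-g(w)\}$.
So an adopted node with $\gamma'(x)=0$ already had zero slack.
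It was marked by induction and remains marked, which proves the claim.

Now consider a pair whose winner has zero slack and is therefore marked.
If the loser is unmarked, then the pair is a descent of $b$, and there are at most $E(b)$ of these.
If the loser is marked, then the pair removes its mark, which happens at most $U(b)$ times.
Altogether, $N\le U(g)+D(g)+U(b)+E(b)$.\qed

\section{Pure Pairing Heaps}\label{sec:pure}

The \emph{pure pairing heap}~\cite{TX} differs from the forward variant only in the second round of \dm.
After the pairing round, a remaining root $y$ of minimum key becomes the parent of all the other remaining roots.
They keep their order and are placed to the left of the old children of $y$.
We regard this as a sequence of links won by $y$, made from right to left.

\begin{theorem}\label{thm:pure}
The pure pairing heap executes any operation sequence that starts with empty heaps in $O(B)$ time.
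\end{theorem}
\begin{proof}
Define $F$ as in Section~\ref{sec:pre}, with $y$ as the only accumulator of the deletion of $r$.
If $y$ is permanent, then all remaining children of $r$ in $F$ are released.
Otherwise, the accumulation round has a single segment, whose head is $y$, and no head link.
It differs from the rounds of Section~\ref{sec:main} in two respects: the head need not be leftmost, and the adopted nodes are not reversed.
These two properties were used only in the last case of the proof of Lemma~\ref{lem:count}, so we check that case again.

Put $t=f(y)$.
By~\eqref{eq:root}, we have $f(r)\le c(y)\le t$.
For $j\le t$, the letters inserted into $W(y)$ enter its open $j$-run.
For $j>t$, every $j$-run of $W(r)$ is closed and does not contain $y$, so it moves intact into $W(y)$, where it may merge with other runs.
Thus $\Phi$ does not increase.

The only possible defect is an ascent at $y$.
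In that case, $W(r)$ has a $j$-run for $j=c(y)+1\le t$.
This run is closed because $j>f(r)$, and it leaves no piece, so $\Phi$ drops by at least $1$.
Hence Lemma~\ref{lem:count} remains valid, and the rest of the proof of Theorem~\ref{thm:main} applies unchanged.
\end{proof}

\end{document}
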